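\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\def\Ind{\setbox0=\hbox{$x$}\kern\wd0\hbox to 0pt{\hss$\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$\smile$\hss}\kern\wd0}
\def\Notind{\setbox0=\hbox{$x$}\kern\wd0\hbox to 0pt{\mathchardef\nn=12854\hss$\nn$\kern1.4\wd0\hss}\hbox to 0pt{\hss$\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$\smile$\hss}\kern\wd0}
\def\ind{\mathop{\Ind}\nolimits}
\def\nind{\mathop{\Notind}\nolimits}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbf}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\dd}{\mathrm d}
\newcommand{\DCF}{\mathrm{DCF}}
\newcommand{\diff}{\mathrm{diff}}
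\newcommand{\gen}[1]{\langle#1\rangle}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\stp}{stp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Four solutions witness nonorthogonality]{Four solutions witness nonorthogonality of\\ algebraic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freitag, Le\'on S\'anchez, Li and Nagloo (2026) showed that if independent generic solutions of an equation of order $n$ can generate a new constant, then $n+3$ of them do. They asked whether bounds of this kind improve when independence is dropped. We show that the optimal bound is then four, whatever the order. The same bound holds for nonorthogonality between any two systems of ordinary or partial differential equations, with no finiteness assumption. For the partial case we prove the Zilber dichotomy for regular types in $\DCF_{0,m}$, left open by Moosa, Pillay and Scanlon (2008). We also show that an ordinary equation of order $n$ with $n+3$ independent generic solutions in the differential closure has infinitely many there, and that this has no analogue for partial equations.
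\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed differential field of characteristic zero, and let $y\notin k$ satisfy an irreducible equation
\begin{equation}\label{ode}
f(y,y',\dots,y^{(n)})=0
\end{equation}
over $k$. In \cite{KS}, Kumbhakar and Srinivasan consider a maximal set $\mf S_{k,f,y}$ of conjugates of $y$ over $k$ which are independent and generate no new constants. They bound its size when $n\le 4$. Building on \cite{FM,FJiM,JM}, Freitag, Le\'on S\'anchez, Li and Nagloo obtained the bound in every order:

\begin{thm}\cite[Theorem 5.1]{FLLN}\label{known}
If $\mf S_{k,f,y}$ is finite, then it has at most $n+2$ elements, and at most one if $k$ is a field of constants.
\end{thm}

Write $p=\tp(y/k)$, and $p^{(N)}$ for the type of $N$ independent realisations of $p$. The theorem says that if $p$ is nonorthogonal to the constants $\C$, then $p^{(n+3)}$ is not weakly orthogonal to $\C$. Likewise, nonorthogonal types $p,q$ of finite ranks $n,n'$ satisfy $p^{(n+3)}\not\perp^w q^{(n'+3)}$ by \cite[Theorem D]{FJiM}. These exponents are optimal, the second pair by work of Jimenez; see \cite[Section 6]{FLLN}. That section ends by asking whether the bounds improve when $p^{(N)}$ is replaced by the partial type $p^N$ of $N$ arbitrary realisations of $p$. Our main result answers this with an absolute constant, and it removes the hypothesis of finite rank.

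\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic zero with $m\geq1$ commuting derivations, and let $p,q$ be complete types over $k$ in $\DCF_{0,m}$, of arbitrary rank.
\begin{enumerate}
\item If $p\not\perp\C$, then some four realisations of $p$ generate a new constant.
\item If $p\not\perp q$, then $p^4\not\perp^w q^4$. That is, there are $a_1,\dots,a_4\models p$ and $b_1,\dots,b_4\models q$ such that $k\gen{a_1,\dots,a_4}$ and $k\gen{b_1,\dots,b_4}$ are not algebraically disjoint over $k$.
\end{enumerate}
None of the fours can be replaced by three.
\end{thm}

Section \ref{four} treats the constants and the locally modular types. This is all that ordinary equations require, and for them Section \ref{ordinary} gives a stronger statement, in which the original relation may involve dependent or nongeneric solutions.

\begin{thm}\label{hered}
Let $m=1$, and let $X,Y$ be the solution sets of two systems over $k$, or any two $k$-invariant sets. If some tuple from $X$ and some tuple from $Y$ are dependent over $k$, then so are some four elements of $X$ and some four elements of $Y$. In particular, if $X$ generates a new constant, then four of its elements do.
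\end{thm}

In order one, \cite[Section 3]{FLLN} also shows that four independent solutions in the differential closure $k^{\diff}$ force infinitely many. The higher order version does not follow from Theorem \ref{known}, since an extension without new constants need not embed in $k^{\diff}$. We prove it in Section \ref{ordinary}.

\begin{thm}\label{closure}
Let $y$ be as in \eqref{ode}, and let $\kappa$ be the supremum of the sizes of independent sets of conjugates of $y$ in $k^{\diff}$. Then either $\kappa\le1$ or $\kappa=|\mf S_{k,f,y}|$. In particular, if $k^{\diff}$ contains $n+3$ independent conjugates of $y$, then it contains infinitely many. If $k$ is a field of constants, two suffice.
\end{thm}

For partial equations one has to understand regular types of infinite transcendence degree. Moosa, Pillay and Scanlon \cite{MPS} proved that such a type is locally modular or nonorthogonal to the regular generic type of a subgroup of the additive group. As far as we know, it has remained open whether the subgroup can be taken to be a field. In Section \ref{regular} we show that it can.

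\begin{thm}\label{dich}
Every regular type in $\DCF_{0,m}$ is locally modular or nonorthogonal to the generic type of a definable field, namely the field of constants of a Lie algebra of linear combinations of the derivations.
\end{thm}

Section \ref{partial} completes the proof of Theorem \ref{main}, and Section \ref{optimal} shows that the bounds are sharp. It also shows that, for partial equations, neither Theorem \ref{closure} nor the bound of \cite{FJiM} on independent solutions survives with any function of the Kolchin polynomial in place of $n+3$. We do not know whether Theorem \ref{hered} holds for $m\ge2$.

\subsection{A note on earlier work}
Bounding nonorthogonality through the transitivity of binding groups is the method of \cite{Hr89,FM,FJaM}. Lemma \ref{groups} is classical in substance; compare \cite{Popov,MWZ}. Proposition \ref{lm} is a variant of Hrushovski's results on locally modular types \cite{Hr87}, and its finite rank case is known. Isolated types of finite rank are studied in \cite{LSM}.

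Linearising a family of subvarieties is the idea of \cite{PZ,MPS}. Our critical modules correspond to the almost simple groups of \cite{CS}, and locally modular examples come from the heat equation \cite{Suer}. The determinant in Section \ref{regular} is that of Sato and Kashiwara \cite{SK}. Lemma \ref{cartan} is a fragment of Cartan's classification of primitive pseudogroups, in the spirit of \cite{GQS}, applied to what is essentially Malgrange's Galois groupoid. The last step of Section \ref{partial} is close to Cassidy's theorem on Zariski dense differential subgroups \cite{Cas89}.

\section{Notions from model theory}\label{prelim}

Fix a saturated model $\U$ of $\DCF_{0,m}$ with derivations $\Delta=\{\delta_1,\dots,\delta_m\}$ and constants $\C$. The letters $k,K,L$ denote small algebraically closed differential subfields. The theory is $\omega$-stable and eliminates quantifiers and imaginaries, and $a\ind_K b$ means that $K\gen a$ and $K\gen b$ are algebraically disjoint over $K$ \cite{McG}.

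\subsection{Regular types}
We use the following facts from \cite[Chapters 1 and 7]{GST}. Two nonorthogonal types are nonorthogonal to a common regular type. A realisation of a regular type $r$ has weight one: it cannot fork with each of two independent tuples. So two types nonorthogonal to $r$ are nonorthogonal to each other. If $r$ is nonorthogonal to a type over $K$, then it is nonorthogonal to all its $K$-conjugates.

Over an $a$-model, every tuple is domination equivalent to an independent tuple of realisations of regular types, which may be taken pairwise equal or orthogonal. Forking defines a pregeometry on the realisations of $r$. Its local modularity depends only on the nonorthogonality class of $r$, and a locally modular type over an $a$-model is modular.

Fix a regular type $r$ nonorthogonal to some type over $k$. For $B\supseteq k$, call $c$ \emph{negligible} over $B$ if every extension of $\stp(c/B)$ is orthogonal to $r$. This notion is transitive in towers and invariant under parallelism, and forking extensions of $r$ are negligible. Call a stationary type \emph{pure} if it is orthogonal to every negligible type. Products of pure types are pure. The next lemma is standard.

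\begin{lem}\label{pure}
\begin{enumerate}
\item Let $B^z$ be the set of elements of $\acl(Bz)$ which are negligible over $B$. Then $\tp(z/B^z)$ is pure.
\item If $p=\tp(a/k)\not\perp r$, there are $e$ and $K\supseteq k$ in $\acl(ka)$ such that $s=\tp(e/K)$ is nonalgebraic, pure, and internal to the $k$-conjugates of $r$. Every regular type nonorthogonal to $s$ is nonorthogonal to $r$. If $r$ is minimal, then $K=k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $z\ind_{B^z}A$, that $c$ is negligible over $A\supseteq B^z$, and that $z\nind_Ac$. The canonical base $b$ of $\stp(Ac/B^zz)$ lies in $\acl(Bz)$ but not in $B^z$. It is definable from a Morley sequence $(A_ic_i)$ in that type, and is independent from the $A_i$ over $B^z$. So it is negligible over $B^z$, hence over $B$, a contradiction.

(2) Choose $A\ind_ka$ and $c\models r|A$ with $a\nind_Ac$. Let $e$ be the canonical base of $\stp(Ac/ka)$. As in (1), $\tp(e/k)$ is internal to the conjugates of $r$. It is not negligible, since $e\nind_Ac$. Put $K=k^e$. A regular type $r'\not\perp s$ is nonorthogonal to an extension $\pi$ of a conjugate of $r$. Then $s\not\perp\pi$, so $\pi$ is a nonforking extension by purity, and $r'\not\perp r$. If $r$ is minimal, no element of $\acl(ke)\setminus k$ is negligible.
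\end{proof}

Realisations $e_1,\dots,e_N$ of $s$ \emph{lift} to $p$: moving $a$ by automorphisms over $K$, we get $a_i\models p$ with $Ke_1\dots e_N\subseteq\acl(ka_1\dots a_N)$.

\subsection{Definable fields}
Let $\tau(a/K)$, the \emph{differential type}, be the degree of the Kolchin polynomial of $a$ over $K$. When $\tau(a/K)\le d$, let $\mu(a/K)$ be $d!$ times the coefficient of degree $d$; the value of $d$ will be clear from the context. This number is additive in towers \cite[Chapter II]{Kol73}. For a definable set we take the maximum over its points.

A \emph{Lie subspace} is a subspace $\F\subseteq\U\Delta$ closed under the bracket. Let $d$ be its codimension and $F$ its field of constants. After renumbering $\Delta$, it has a commuting basis
\[D_j=\delta_j+\sum_{i\le d}a_{ji}\delta_i\qquad(d<j\le m).\]
Let $\F$ be defined over $K$. An element $u\in F$ is \emph{generic} over $K$ if the $\delta^\alpha u$, $\alpha\in\mathbb N^d$, are algebraically independent over $K$; equivalently, $\tau(u/K)=d$. By additivity, the generic type $r_F$ is regular and orthogonal to every type with $\tau<d$.

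Choose \emph{coordinates} $t\in F^d$ with $\det(\delta_lt_i)_{l,i\le d}\ne0$, and define $\partial_1,\dots,\partial_d$ in the span of $\delta_1,\dots,\delta_d$ by $\partial_it_i=1$ and $\partial_it_l=0$ for $l\ne i$. The $\partial_i$ and $D_j$ form a commuting basis of $\U\Delta$, for which $\U$ is again differentially closed. So the reduct $(\U,D_{d+1},\dots,D_m)$ is a model of $\DCF_{0,m-d}$ with constants $F$, and the structure induced on $F$ is that of $(F,\partial)\models\DCF_{0,d}$; see \cite[Chapter 0]{Kol85} and \cite{Suer}. Every $\F$-stable field is linearly disjoint from $F$ over its intersection with $F$.

\subsection{Binding groups}
The following is in \cite[Section 2]{JM} and \cite[Section 2]{FJaM}.

\begin{fact}\label{binding}
Let $s\in S(K)$ be nonalgebraic and $\C$-internal. If $s\perp^w\C$, then $s$ is isolated, and the group induced on $s(\U)$ by $\Aut(\U/K\C)$ is $K$-definable. This action is isomorphic, definably over $K^{\diff}$, to the constant points of a transitive action of a connected algebraic group over $K\cap\C$. If $s^{(2)}\perp^w\C$, there is a dense orbit on pairs.
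\end{fact}

\section{The constants and locally modular types}\label{four}

\begin{lem}\label{groups}
Over an algebraically closed field of characteristic zero, let a connected algebraic group act transitively on an infinite variety $\mb S$, with a dense orbit on $\mb S^2$. Then $\mb S$ has an infinite equivariant quotient $\mb X$, on which the induced group $\mb G$ is of one of two kinds:
\begin{enumerate}
\item[(i)] $\mb G$ is simple and $\mb X=\mb G/\mb P$, with $\mb P$ a maximal parabolic subgroup;
\item[(ii)] $\mb X=V$ is a vector space and $\mb G=V\rtimes\mb L$, with $\mb L\le GL(V)$ connected and irreducible.
\end{enumerate}
In both cases $\mb X$ embeds equivariantly in a projective space, and contains all but at most one point of some line.
\end{lem}

\begin{proof}
Take a quotient $\mb X=\mb G/\mb H$ of least positive dimension, with $\mb G$ acting faithfully. Every nontrivial connected normal subgroup of $\mb G$ is then transitive.

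If $\mb G$ is not semisimple, it has a minimal nontrivial connected commutative normal subgroup $V$, which acts regularly. So $\mb G=V\rtimes\mb L$, where $\mb L$ is connected and has a dense orbit on $V$. A connected group acts trivially on a torus or an abelian variety. By minimality, $V$ is therefore an irreducible vector group, and we are in case (ii).

Let $\mb G$ be semisimple. If $\mb H$ were reductive, $\mb X$ would be affine, and some nontrivial irreducible $\mb G$-module and its dual would both have nonzero $\mb H$-fixed vectors. The resulting matrix coefficient would give a nonconstant invariant function on $\mb X^2$. So $\mb H$ is not reductive, and it lies in a maximal parabolic subgroup $\mb P$ by the Borel--Tits theorem. Passing to $\mb G/\mb P$ gives case (i). Embed it by the corresponding fundamental weight. The orbit of the highest weight line under the $SL_2$ of the corresponding simple root is a line.
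\end{proof}

\begin{lem}\label{cross}
Let $s\in S(K)$ be nonalgebraic and $\C$-internal, with $s^{(2)}\perp^w\C$. Then $s(\U)$ has a $K$-definable quotient $\mb X$ as in Lemma \ref{groups}, on which the cross-ratio of four distinct collinear points is a $K$-definable function to $\C$.
\end{lem}

\begin{proof}
Apply Lemma \ref{groups} over $K\cap\C$ to the action in Fact \ref{binding}. The resulting equivalence relation and the graph of the cross-ratio are defined over $K^{\diff}$, and are invariant under $\Aut(\U/K\C)$. So their codes lie in $K^{\diff}\cap K\C=K$.
\end{proof}

\begin{prop}\label{const}
If $p\in S(k)$ is nonorthogonal to $\C$, then four realisations of $p$ generate a new constant. If also $q\not\perp\C$, then $p^4\not\perp^wq^4$.
\end{prop}

\begin{proof}
Let $s\in S(k)$ be the $\C$-internal type given by Lemma \ref{pure}. If $s^{(2)}\not\perp^w\C$, two realisations of $s$ generate a new constant. Otherwise apply Lemma \ref{cross}, and choose four realisations whose images are collinear with cross-ratio outside $k$. Lift to $p$. A field whose algebraic closure contains a constant outside $k$ contains one itself. Finally, all constants outside $k$ have the same type over $k$, so we can arrange that $p$ and $q$ produce the same one.
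\end{proof}

\begin{prop}\label{lm}
If $p,q\in S(k)$ are nonorthogonal to a locally modular regular type $r$, then $p^2\not\perp^wq^2$. If $r$ is minimal, then $p^{(2)}\not\perp^wq^{(2)}$.
\end{prop}

\begin{proof}
Let $s_1\in S(K_1)$ and $s_2\in S(K_2)$ be given by Lemma \ref{pure} for $p$ and $q$, and put $K=\acl(K_1K_2)$. As $s_1\not\perp s_2$, there are $B\supseteq K$, $e\models s_1|B$ and $f\models s_2|B$ with $e\nind_Bf$. Put $z=(e,f)$. By purity these conditions persist when $B$ is replaced by $B^z$, so we may assume that $\tp(z/B)$ is pure. Let $z'=(e',f')$ be an independent copy of $z$ over $B$. Then $e\ind_Ke'$ and $f\ind_Kf'$. We claim that $ee'\nind_Kff'$.

Suppose not. Then $e,e',f,f'$ are independent over $K$, and so $z\nind_KB$. Choose an $a$-model $\mf M\supseteq K$, independent from $Bzz'$ over $K$, which carries a modular regular type $r_0\not\perp r$. Over $\mf M$, the tuple $z$ is domination equivalent to an independent tuple $x$ of realisations of $r_0$. Thus $x\nind_{\mf M}B$. If $x,x_1,x_2,\dots$ is a Morley sequence in $\stp(x/\mf MB)$, then $x\nind_{\mf M}x_1\dots x_N$ for some $N$. By modularity, some $w\models r_0$ forks over $\mf M$ with both $x$ and $x_1\dots x_N$. These two tuples are independent over $\mf MB$, so weight one gives $w\nind_{\mf M}B$.

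Hence $w$ is negligible over $\mf MB$. By purity, each of $z,z'$ is independent from $\mf Mw$ over $B$, so they have the same type over $\mf Mw$. Since $w$ forks with $z$ over $\mf M$, it also forks with $z'$. This contradicts weight one, as $z\ind_{\mf M}z'$, and the claim follows.

Lift $e,e'$ to $a,a'\models p$, and $f,f'$ to $b,b'\models q$. If $aa'\ind_kbb'$, then $K_1ee'\ind_kK_2ff'$, against the claim. If $r$ is minimal, then $K=k$ and the lifts can be chosen with $a\ind_ka'$ and $b\ind_kb'$.
\end{proof}

\section{Ordinary differential equations}\label{ordinary}

In this section $m=1$. We use the theorem of Hrushovski and Sokolovi\'c \cite{HS,Marker}. A minimal type is trivial, or nonorthogonal to $\C$, or locally modular and nonorthogonal to the Manin kernel $A^\sharp$ of a simple abelian variety which does not descend to $\C$. Two such kernels are nonorthogonal if and only if the abelian varieties are isogenous.

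\begin{proof}[Proof of Theorem \ref{hered}]
Suppose first that some $a\in X$ has a differentially transcendental coordinate $a^1$. Take $b\in Y$ with a coordinate $b^1\notin k$, and move $a$ so that $a\ind_kb$. Then $a^1+b^1$ is differentially transcendental, so it is a coordinate of a conjugate $a'$ of $a$. Hence $aa'\nind_kb$.

By symmetry we may now assume that all elements of $X$ and $Y$ have finite rank. For each such element $a$, write $\acl(ka)$ as a finite tower of algebraically closed fields over $k$, each step being almost internal to a minimal type. Suppose the minimal types arising from $X$ were all orthogonal to those arising from $Y$. Then every tuple from $X$ would be independent from every tuple from $Y$, by induction on the lengths of the towers.

So there are $a\in X$, $b\in Y$, $K\subseteq\acl(ka)$ and $K'\subseteq\acl(kb)$ such that $\tp(a/K)$ and $\tp(b/K')$ are nonorthogonal to one minimal type. Apply Proposition \ref{const} or \ref{lm} to their nonforking extensions to $\acl(KK')$. This gives $\bar a\in X^4$ and $\bar b\in Y^4$ which are dependent over $KK'$. Since $K\subseteq\acl(k\bar a)$ and $K'\subseteq\acl(k\bar b)$, they are dependent over $k$. For the last assertion take $Y=\C$.
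\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}]
Let $p=\tp(y/k)$. We have $\kappa\ge N$ if and only if $p^{(N)}$ is isolated, and $|\mf S_{k,f,y}|\ge N$ if and only if $p^{(N)}\perp^w\C$. The first condition implies the second. Assume that $p^{(2)}$ is isolated and that $p^{(N)}\perp^w\C$. We show that $p^{(N)}$ is isolated.

First, $p$ is orthogonal to all Manin kernels as above. Suppose that $p\not\perp A^\sharp$. Then $A$ is isogenous to an independent $k$-conjugate of itself, so after specialising we may take $A$ over $k$. Its torsion is Kolchin dense in $A^\sharp$. So if $q$ is the generic type of $A^\sharp$, then $q^{(2)}$ is finitely satisfiable in $k$. Let $\theta$ isolate $p^{(2)}$. For any formula $\varphi$ over $k$, the formula
\[\exists x,x'\,\big(\theta(x)\wedge\theta(x')\wedge\varphi(x,v)\wedge\neg\varphi(x',v)\big)\]
has no solution in $k$, so it is not in $q^{(2)}$. Thus $p^{(2)}\perp^wq^{(2)}$, contradicting Proposition \ref{lm}.

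Let $g(y)$ generate the field of all elements of $k\gen y$ with $\C$-internal type over $k$. Every element of $\acl(ky)$ with $\C$-internal type is algebraic over $k\gen{g(y)}$. By Fact \ref{binding}, $\tp(g(y)/k)^{(N)}$ is isolated. So a single formula over $k$ says that $a_1,\dots,a_N$ are pairwise independent realisations of $p$ whose images $g(a_i)$ are jointly independent. It suffices to prove that such $a_i$ are jointly independent.

Take an $a$-model $\mf M$ independent from $a_1\dots a_N$ over $k$. Over $\mf M$, each $a_i$ is domination equivalent to an independent tuple $(c_i,x_i)$ in $\acl(\mf Ma_i)$. Here $c_i$ consists of constants, and $x_i$ of realisations of trivial minimal types which are pairwise equal or orthogonal. The canonical base of $\stp(\mf Mc_i/ka_i)$ is $\C$-internal, so $a_i\ind_{kg(a_i)}\mf Mc_i$. Therefore $c_i\in\acl(\mf Mg(a_i))$, and the $c_i$ are jointly independent over $\mf M$. The entries of the $x_i$ are pairwise independent, hence jointly independent by triviality. They are also independent from the $c_i$, by orthogonality. By domination the $a_i$ are independent over $\mf M$, and so over $k$.

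This proves the alternative. If every $p^{(N)}$ is isolated, then $p$ stays isolated over each finite Morley sequence, so $k^{\diff}$ contains an infinite one. The numerical statements now follow from Theorem \ref{known}.
\end{proof}

\section{Regular types in several derivations}\label{regular}

Let $\D=\U[\Delta]$, filtered by order, with graded ring $R=\U[\xi_1,\dots,\xi_m]$ and principal symbol $\sigma$. A finitely generated left module $M$ has a characteristic variety $\Ch(M)\subseteq\U^m$, a dimension and a multiplicity. The functor $M\mapsto\Hom_\D(M,\U)$ is an exact duality between these modules and the definable subgroups of powers of $\mathbb G_a$, and $\dim M$ is the differential type of the group \cite{Cas72,Kol85}.

For $E=K\gen a$, the K\"ahler differentials $\Omega_{E/K}$ form a finitely generated $E[\Delta]$-module. For $c\in E$, the submodule generated by $\dd c$ has dimension $\tau(c/K)$ \cite{Johnson}. If $a$ is generic in the group of $M=\U\otimes_KM_K$, then $\Omega_{E/K}=E\otimes_KM_K$.

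A nonzero module is \emph{critical} if its proper quotients have smaller dimension. Every nonzero module has a cyclic critical submodule: minimise the dimension and then the multiplicity. A module of dimension $d$ with no nonzero submodule of smaller dimension has a finite filtration with critical factors of dimension $d$.

\begin{fact}\label{micro}
\begin{enumerate}
\item \cite{vdE,AVV} Let $\mf p\subset R$ be a homogeneous prime, and $S$ the set of homogeneous elements outside $\mf p$. There is a canonical complete filtered ring $\mc E_{\mf p}\supseteq\D$, flat over $\D$, with graded ring $S^{-1}R$. If $M$ has a good filtration, then $\mc E_{\mf p}\otimes_\D M$ is complete and separated, with graded module $S^{-1}\gr M$.
\item \cite{Gabber} The ideal of each component of $\Ch(M)$ is closed under the Poisson bracket.
\end{enumerate}
\end{fact}

The next lemma produces a field from a bilinear differential operator. The derivations act on tensor products over $\U$ by the Leibniz rule.

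\begin{lem}\label{bilinear}
Let $M_0,M_1$ be critical of dimension $d\ge1$. Suppose that $M_0\otimes_\U M_1$ has a nonzero finitely generated submodule $M_2$ of dimension at most $d$. Then there are a Lie subspace $\F$ of codimension $d$ and a field $K$ with the following property. If $w$ is generic in $W=\Hom_\D(M_0,\U)$ over $K$, then $K\gen w$ contains a generic element of $F$.
\end{lem}

\begin{proof}
We may assume that $M_2$ is critical.

\emph{Step 1: a linear component.} For $i=0,1$, choose a $d$-dimensional component $V_i$ of $\Ch(M_i)$, with ideal $\mf p_i$. The map $M_i\to\mc E_{\mf p_i}\otimes M_i\ne0$ is injective. Otherwise it would factor through a module of dimension less than $d$, whose microlocalisation vanishes. Give $M_i$ the induced filtration. Then $\gr M_i$ has a finite filtration whose factors are torsion-free over $R/\mf p_i$. Therefore
\[\gr(M_0\otimes M_1)=\gr M_0\otimes\gr M_1\]
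has a finite filtration whose factors are torsion-free over the coordinate ring of $V_0\times V_1$.

An operator $P\in\D$ acts on this graded module by $\sigma(P)(\xi+\eta)$. So if $P$ kills a nonzero element of $M_2$, then $\sigma(P)$ vanishes on $V_0+V_1$. Thus $V_0+V_1\subseteq\Ch(M_2)$. The closure of $V_0+V_1$ is irreducible, has dimension at most $d$, and contains both cones $V_0$ and $V_1$. Hence $V_0=V_1$ is a linear subspace, and it is a component of $\Ch(M_2)$. Its ideal $\mf p$ is generated by the symbols of a subspace $\F\subseteq\U\Delta$, which is a Lie subspace by Fact \ref{micro}(2). Choose $D_j$, $t$ and $\partial_i$ as in Section \ref{prelim}.

\emph{Step 2: a determinant.} Put $\mc E=\mc E_{\mf p}$ and $\mc M=\mc E\otimes M_2$. Nonzero elements of $\U[\partial_1,\dots,\partial_d]$ are invertible in $\mc E$. Let $Q\subseteq\mc E$ be the closure of the division ring they generate. It is a division ring, and the symbol is a homomorphism $Q^\times\to\U(\xi')^\times$, where $\xi'=(\sigma\partial_1,\dots,\sigma\partial_d)$. Moreover
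\begin{equation}\label{comm}
\ord(xy-yx)\le\ord x+\ord y-1.
\end{equation}
Some power $\mf p^N$ kills $\gr\mc M$, so $\gr\mc M$ is free of finite rank $n\ge1$ over $\gr Q$. By completeness, $\mc M$ has dimension $n$ over $Q$. For a $Q$-linear automorphism $h$ of $\mc M$, let $x\in Q^\times$ represent the Dieudonn\'e determinant of its matrix $g$, and put $\det h=\sigma(x)$. This does not depend on the basis.

We claim that \emph{$\det h\in F(\xi')$ if $h$ is $\mc E$-linear}. Fix $D=D_j$. The derivation $x\mapsto x'=[D,x]$ preserves $Q$ and does not raise order. On symbols it applies $D$ to the coefficients. On $\mc M$, the operator $D^N$ raises order by at most $N-1$.

Choose an irrational $\lambda$ with $1-1/N<\lambda<1$, and a central variable $\epsilon$ of order $-\lambda$. Let $\tilde Q$ be the ring of series $\sum_{i\in\mathbb Z}q_i\epsilon^i$, with $q_i\in Q$ and $\ord q_i-i\lambda\to-\infty$ as $|i|\to\infty$. Each nonzero series has a unique term of highest order, so $\tilde Q$ is a division ring. It satisfies \eqref{comm}. Hence $\ord(c-1)\le-1$ for every $c$ in the commutator subgroup of $\tilde Q^\times$.

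The series $\phi=\exp(\epsilon[D,\cdot\,])$ is an automorphism of $\tilde Q$. By the choice of $\lambda$, the series $\exp(\epsilon D)$ converges on $\tilde Q\otimes_Q\mc M$. It is a $\phi$-semilinear bijection commuting with $h$. If $U$ is its matrix, then $\phi(g)U=Ug$. So $\phi(g)$ and $g$ have the same Dieudonn\'e determinant over $\tilde Q$, and
\[\ord\big(\phi(x)x^{-1}-1\big)\le-1.\]
The coefficient of $\epsilon$ here is $x'x^{-1}$. Thus $\ord(x'x^{-1})\le\lambda-1<0$, which says that $D$ kills $\sigma(x)$. This holds for every $j$, and the claim follows.

\emph{Step 3.} Each $w\in W$ gives a $\D$-linear map $h_w=w\otimes1\colon M_2\to M_1$, and $h_{w_0}\ne0$ for some $w_0$. Both modules are critical of dimension $d$. So a nonzero $h_w$ is injective with cokernel of smaller dimension, and it becomes an isomorphism over $\mc E$.

Let all the data be defined over $K$, let $w$ be generic over $K$, and put $h=h_{w_0}^{-1}h_w$. Write $\det h$ in lowest terms with a monic denominator. Its coefficients lie in $F$ by Step 2. They are fixed by $\Aut(\U/Kw)$, so they lie in $K\gen w$. Replacing $w$ by $2w$, which has the same type, multiplies $\det h$ by $2^n$. So some coefficient $u$ is not in $K$. Since $M_0$ is critical, $\dd u$ generates a module of dimension $d$. Thus $\tau(u/K)=d$, and $u$ is generic in $F$.
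\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
Let $r$ be regular and not locally modular. By the main theorem of \cite{MPS}, we may assume that $r$ is the generic type of a definable subgroup $G\le\mathbb G_a$. The generic type of a nonzero quotient of $G$ is regular and nonorthogonal to $r$. So we may assume that $G=\Hom_\D(M,\U)$, with $M$ cyclic and critical of dimension $d$. If $d=0$, then $G\cong\C$. Suppose that $d\ge1$ and that $r$ is orthogonal to every $r_F$. We show that $r$ is modular, a contradiction. Let $G$ be defined over $k$.

\emph{Claim. Let $K\supseteq k$ and $a\in G^n$. Suppose that every $c\in E=K\gen a$ with $\tau(c/K)<d$ lies in $K$. Then $a$ is generic over $K$ in a $K$-definable coset of a subgroup of $G^n$.}

Regard the elements $x$ of $M_K^n$ as linear differential functions on $G^n$. The map $x\mapsto\dd(x(a))$ makes $\Omega_{E/K}$ a quotient of $E\otimes_KM_K^n$. Let $\bar\Omega$ be the quotient of $\Omega_{E/K}$ by its largest submodule of dimension less than $d$, and write images in $\bar\Omega$ with a bar. Let $N$ be the kernel of $E\otimes_KM_K^n\to\bar\Omega$. Define
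\[\beta\colon N\to\bar\Omega\otimes_E\bar\Omega,\qquad\sum l_i\otimes x_i\mapsto\sum\overline{\dd l_i}\otimes\bar x_i.\]
This map commutes with $\Delta$. It is $E$-linear because $\sum l_i\bar x_i=0$ on $N$.

Suppose that $\beta\neq0$. The largest submodule of $\U\otimes_E\bar\Omega$ of dimension less than $d$ is invariant under $\Aut(\U/E)$, so it descends to $E$ and vanishes. Thus $\U\otimes_E\bar\Omega$ is filtered by critical modules of dimension $d$. For some two of these factors, $M_0\otimes M_1$ contains a nonzero subquotient of $\U\otimes_EN$. So Lemma \ref{bilinear} applies.

Now $M_0$ is a subquotient of $M^n$ and $M$ is critical, so $M_0$ and $M$ have isomorphic nonzero submodules. Dually, $W$ and $G$ have a common nonzero quotient, with kernels of differential type less than $d$. Over a large enough $K'$, take generic $w\in W$ and $g\in G$ with the same image. The generic element $u\in F\cap K'\gen w$ given by the lemma has $\tau(u/K'\gen g)<d$. So $r\not\perp r_F$, contrary to assumption.

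Hence $\beta=0$. Take a $K$-basis $(x_i)$ of $M_K^n$, and a subset $(x_i)_{i\in I}$ which maps to a basis of $\bar\Omega$. Then $N$ is spanned by elements $x_j-\sum_{i\in I}c_{ji}x_i$ with $j\notin I$. From $\beta=0$ we get $\overline{\dd c_{ji}}=0$, so $\tau(c_{ji}/K)<d$ and $c_{ji}\in K$. Thus $N=E\otimes_KN_0$ for a submodule $N_0\subseteq M_K^n$. In the same way $x(a)\in K$ for all $x\in N_0$. These values define a coset containing $a$. The remaining coordinates $x_i(a)$, $i\in I$, are algebraically independent over $K$, so $a$ is generic in the coset. This proves the claim.

For any $B\supseteq k$ and $a\in G^n$, the claim applies to the field $K$ of all $c\in\acl(Ba)$ with $\tau(c/B)<d$. Take $n=1$. Proper subgroups of $G$ have differential type less than $d$. So $x\in G$ is nongeneric over $B$ exactly when $\tau(x/B)<d$.

For modularity it is enough to show the following. If $\{x,y,z_1,\dots,z_n\}$ is a minimal dependent set of realisations of $r$, with $n\ge1$, then some $w\models r$ in the closure of $\bar z$ has $x$ in the closure of $\{y,w\}$. Apply the claim to $(x,y,\bar z)$ with $B=k$, obtaining $K$ and a coset $Z$ of $H\le G^{n+2}$. By additivity of $\mu$, each projection $H\to G^{n+1}$ omitting one coordinate is surjective, with kernel of differential type less than $d$. Choose $w$ with $(x,y,w,0,\dots,0)\in Z$. Then $(0,0,z_1-w,z_2,\dots,z_n)\in H$. Therefore $\tau(w/K\bar z)<d$ and $\tau(x/Kyw)<d$, and the same holds with $k$ in place of $K$. Since $x$ is generic over $ky$, the element $w$ is generic, as required.
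\end{proof}

\section{Partial differential equations}\label{partial}

It remains to treat types nonorthogonal to $r_F$, where $\F$ has codimension $d\ge1$. There is a new difficulty. The base field need not contain coordinates for $F$, so an element of $K\gen F$ need not be interdefinable over $K$ with a tuple from $F$. A differential form is an example. We deal with this by measuring the changes of coordinates which preserve $K$.

\begin{lem}\label{defined}
If $r_F$ is nonorthogonal to a type over $k$, then $\F$ is defined over $k$.
\end{lem}

\begin{proof}
Let $\F'$ be a $k$-conjugate of $\F$. Over some $K$ there are dependent generic elements $u\in F$ and $u'\in F'$. The submodules of $\U\otimes\Omega_{K\gen{u,u'}/K}$ generated by $\dd u$ and $\dd u'$ then meet nontrivially. They are isomorphic to $\D/\D\F$ and $\D/\D\F'$. The graded module of $\D/\D\F$ is a domain, so each of its nonzero submodules has characteristic variety $\F^\perp$. Hence $\F=\F'$.
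\end{proof}

\subsection{Changes of coordinates}
Let $\F$ be defined over $k\subseteq K$, with $1\le d<m$, and fix coordinates $t$. Let $E_0=KF$ be the compositum of fields, and put
\[E_N=E_0(\delta^\alpha t:\alpha\in\mathbb N^d,\ |\alpha|\le N).\]
For $u\in\U$ put $\hat u=\sum_{\alpha\in\mathbb N^d}\delta^\alpha u\,z^\alpha/\alpha!$, and let $T=\hat t-t$, an invertible formal map. For $u\in F$ the chain rule gives
\begin{equation}\label{chain}
\hat u=\sum_\alpha\partial^\alpha u\;T^\alpha/\alpha!.
\end{equation}
Let $D_j$ act on coefficients, and put $\nabla_j=D_j+\sum_{i\le d}(\hat a_{ji}-a_{ji})\,\partial/\partial z_i$. Then $\nabla_j\hat u=\widehat{D_ju}$. So the monomials in $T$ are a fundamental system of solutions of the linear system over $k$ which the $\nabla_j$ define on $(z)/(z)^{N+1}$. Hence $E_N/E_0$ is a Picard--Vessiot extension for $\F$, with constants $F$. Each $\delta\in\Delta$ maps $E_N$ into $E_{N+1}$, and $\bigcup_NE_N=K\gen F$.

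The Galois group of $E_N/E_0$ acts by $T\mapsto\varphi\circ T$ modulo $(z)^{N+1}$, where $\varphi$ is a formal map over $F$. Its Lie algebra consists of the derivations of $E_N/E_0$ which commute with $\F$. These act by $T\mapsto X\circ T$, for truncated vector fields $X=X(y)$ over $F$. For $N\geq 1$, let $\mf l^N$ be the space of those $X$ whose derivation kills $E_{N-1}$. They are homogeneous of degree $N$, and $\dim\mf l^N=\trdeg(E_N/E_{N-1})$. Put $\mf l^0=F^d$.

The sum $\mf l=\bigoplus_N\mf l^N$ is a Lie algebra of polynomial vector fields. In positive degrees this holds because restriction between the Galois groups is surjective. For brackets with $\mf l^0$, let $\theta$ be the derivation attached to $X\in\mf l^{N+1}$, with $N\ge1$. Then $\theta\circ\partial_i$ is a derivation on $E_N$ which kills $E_{N-1}$ and commutes with $\F$. Since $\delta_l\hat t=\partial\hat t/\partial z_l$, it sends $T$ to $(\partial X/\partial y_i)\circ T$ modulo $(z)^{N+1}$. So $\partial X/\partial y_i\in\mf l^N$.

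The graded dual of $\mf l$ is therefore a quotient of the module $F[\xi_1,\dots,\xi_d]^d$. Let $\mu_K$ be its rank, so that
\begin{equation}\label{growth}
\trdeg(E_N/E_0)=\mu_KN^d/d!+O(N^{d-1}).
\end{equation}
For a linear form $\xi$ on $F^d$, the dual of the fibre at $\xi$ is
\[\mf g_\xi=\{v\in F^d:\xi^Nv\in\mf l^N\text{ for all }N\}.\]
For general $\xi$ these spaces form a vector bundle of rank $\mu_K$. Let $P_K$ be their span. Taking homogeneous parts of the bracket $[e^\xi v,e^\eta w]$ gives
\begin{equation}\label{bracket}
\eta(v)w-\xi(w)v\in\mf g_{\xi+\eta}\qquad(v\in\mf g_\xi,\ w\in\mf g_\eta).
\end{equation}
For $u\in F$, let $\partial u$ be the linear form $v\mapsto\sum v_i\partial_iu$.

\begin{lem}\label{cartan}
\begin{enumerate}
\item If $u\in F$ and $\partial u$ does not vanish on $P_K$, then $u$ is generic over $K$.
\item If $\mu_K\ge2$, then $\dim P_K\le\mu_K+1$, and $P_K$ is the common kernel of the forms $\partial u$ with $u\in F$ nongeneric over $K$.
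\end{enumerate}
\end{lem}

\begin{proof}
(1) For general $\xi$, the form $\partial u$ is nonzero on $\mf g_\xi$, and the powers $\xi^N$ of such $\xi$ span the forms of degree $N$. So $X\mapsto\partial u(X)$ maps $\mf l^N$ onto the forms of degree $N$. By \eqref{chain}, the $\delta^\alpha u$ with $|\alpha|=N$ are algebraically independent over $E_{N-1}$, which contains the lower derivatives. This holds for all $N\geq1$, so $u$ is generic.

(2) Write $P=P_K$. Let $\eta,\zeta$ be general, let $c\in\{1,2\}$, and put $\xi=\zeta-c\eta$. Choose $v\in\mf g_\xi$ with $\eta(v)\ne0$. Since $\mf g_{c\eta}=\mf g_\eta$, relation \eqref{bracket} gives
\[\mf g_\eta\cap\ker(\zeta-c\eta)\subseteq\mf g_\zeta.\]
If $\eta$ is nonzero on $\mf g_\eta$, these two hyperplanes span $\mf g_\eta$. Then $\mf g_\eta=\mf g_\zeta=P$. Otherwise $\mf g_\eta\subseteq\ker\eta$ and $\mf g_\eta\cap\ker\zeta\subseteq\mf g_\zeta$, so $\mf g_\eta+\mf g_\zeta$ has dimension $\mu_K+1$. For a third general form $\xi$, this sum contains
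\[\mf g_\xi=(\mf g_\xi\cap\ker\eta)+(\mf g_\xi\cap\ker\zeta).\]
In this second case, then, $\dim P=\mu_K+1\ge3$ and $\mf g_\xi=P\cap\ker\xi$.

Identify $v\in F^d$ with $\sum v_i\partial_i$, and put $\mc P=\F+\U P\subseteq\U\Delta$. Another choice of $t$ replaces $T$ by $\psi\circ T$, with $\psi$ defined over $F$, and does not change $\mc P$. So $\mc P$ is defined over $K$. So is the $\U$-bilinear map $\omega\colon\mc P\times\mc P\to\U\Delta/\mc P$ induced by the bracket. The $D_j$ commute with the elements of $F^d$. Hence $\omega$ is determined by its restriction $P\times P\to F^d/P$, which is equivariant for the Galois group of $E_1/E_0$.

Apply this to $\xi v\in\mf l^1$, where $\xi$ is general and $v\in\mf g_\xi$. This element acts as zero on $F^d/P$, so
\[\xi(a)\,\omega(v,b)+\xi(b)\,\omega(a,v)=0\qquad(a,b\in P).\]
Thus $\omega(\mf g_\xi,P\cap\ker\xi)=0$. In both cases above, it follows that $\omega=0$. So $\mc P$ is a Lie subspace over $K$ which properly contains $\F$. Its constants are nongeneric elements of $F$, and coordinates for $\mc P$ cut out $P$. Together with (1), this proves (2).
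\end{proof}

\begin{lem}\label{drop}
Let $K\subseteq L$.
\begin{enumerate}
\item If $L\cap F=K\cap F$ and some $o\in L\cap K\gen F$ has $\tau(o/K)=d$, then $\mu_L<\mu_K$.
\item Suppose that $\mu_K\ge1$, and that every element of $F$ generic over $K$ is generic over $L$. Then $\mu_L\ge1$. If moreover $\mu_L\ge2$, then $\mu_K\le\mu_L+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Say $o\in E_{N_0}$. Its derivatives of order at most $N$ lie in $L\cap E_{N+N_0}$. They have the same transcendence degree over $KF$ as over $K$, by linear disjointness. Now compare \eqref{growth} for $K$ and for $L$.

(2) If $\mu_L\ge2$, Lemma \ref{cartan} gives $P_K\subseteq P_L$. Hence $\mu_K\le\dim P_L\le\mu_L+1$.

Suppose that $\mu_L=0$, and let $u\in F$ be generic over $L\gen t$. By \eqref{growth}, for large $N$ the $\F$-stable field $L(\delta^\alpha u:1\le|\alpha|\le N)$ is not algebraically disjoint from $LF$ over $L$. So it contains an element $\phi\in F\setminus L$. Rewrite $\phi$ as a quotient $A/B$ of coprime polynomials in the $\partial^\alpha u$, with $B$ monic. Since $\F$ kills $\phi$ and the $\partial^\alpha u$, the coefficients lie in $F$. Let $\nu\ge1$ be the order of $A/B$, and fix $0\ne v\in P_K$.

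For almost all $c\in\mathbb Q$, the polynomial $A-cB$ has an irreducible factor $A_c$ of order $\nu$. These factors are pairwise coprime, so one of them does not divide $B\cdot\partial u(v)$. The latter polynomial has order at most $\nu$, so it does not vanish on the general component of $A_c$ \cite[IV.6]{Kol73}. Thus some $u_0\in F$ has $\phi(u_0)=c$ and $\partial u_0(v)\ne0$. It is generic over $K$ by Lemma \ref{cartan}(1), but not over $L$, a contradiction.
\end{proof}

\subsection{The proof of the main theorem}

\begin{prop}\label{field}
If $p\in S(k)$ is nonorthogonal to $r_F$, with $d\ge1$, then $p^4\not\perp^wr_F$.
\end{prop}

\begin{proof}
By Lemma \ref{defined}, $r_F$ is a type over $k$. Let $s=\tp(e/K)$ be given by Lemma \ref{pure}. It is $F$-internal, and by purity every nonalgebraic element in the algebraic closure of a Morley sequence in $s$ has differential type $d$. By lifting, it suffices to find four realisations of $s$ and an element of $F$ which is generic over $K$ but not over them. Suppose there are none.

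\emph{Step 1: $s^{(2)}\perp^wF$.} Let $e_1,\dots,e_4$ be a Morley sequence in $s$, and put $L_i=\acl(Ke_1\dots e_i)$. An element of $(L_4\cap F)\setminus K$ would be generic over $K$. So $L_4\cap F=K\cap F$, and in particular $d<m$.

Suppose that $e_1e_2\nind_KF$. Then $e_2\nind_Ke_1F$, and so $e_{i+1}\nind_{L_i}F$ for $i=1,2,3$. The field of definition of the differential ideal of $e_{i+1}$ over $L_i\gen F$ is fixed by $\Aut(\U/L_ie_{i+1})$. So it contains an element of $L_{i+1}\cap L_i\gen F$ outside $L_i$, which has differential type $d$ over $L_i$ by purity. Lemma \ref{drop}(1) gives
\[\mu_{L_1}>\mu_{L_2}>\mu_{L_3}>\mu_{L_4}.\]
By Lemma \ref{drop}(2), $\mu_{L_4}\ge1$. Hence $\mu_{L_3}\ge2$ and $\mu_{L_1}\ge\mu_{L_3}+2$, which contradicts the same lemma.

\emph{Step 2: a Kolchin dense orbit.} In the reduct to $\F$, the type of $e$ over $K$ is internal to the constants $F$. Indeed $B\gen F=BF$ for every differential field $B\supseteq K\gen t$. By Step 1, Lemma \ref{cross} applies in the reduct. It gives a $K$-definable quotient $\mb X$, with group $\mb G$ and a $K$-definable cross-ratio. Using parameters, we identify $\mb X$ and $\mb G$ with the $F$-points of algebraic varieties.

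Let $x\in\mb X$ be the image of $e$, and let $Y\subseteq\mb X$ be the set of realisations of $\tp(x/K)$ in $\U$. Let $\Gamma\le\mb G$ be the group induced by $\Aut(\U/KF)$. It is definable by the binding group theorem. Its Zariski closure $\mb G'$ is invariant under $\Aut(\U/K)$, so it is $K$-definable in the reduct, and hence normal in $\mb G$. By Step 1, $\Gamma$ is transitive on $Y$, and the stabiliser $\Gamma_x$ is transitive on the realisations independent from $x$. Since $\tau(x/K)=d$, we get $\mu(\Gamma_x)>0$.

For a definable subgroup $H\le\mb G$, the differential Lie algebra of $H$ is the solution set in $\Lie\mb G$ of linear $\partial$-equations, and it has the same value of $\mu$ as $H$ \cite[Chapter VIII]{Kol85}. Extend scalars to $F(\xi_1,\dots,\xi_d)$, and let $\mf s(H)\subseteq\Lie\mb G$ be the common kernel of the principal symbols of all these equations. Then $\dim\mf s(H)=\mu(H)$, and $\mf s$ preserves inclusions. The space $\mf s(H)$ lies in the Lie algebra of the Zariski closure of $H$, and is stable under the adjoint action of that closure. So $\mf a=\mf s(\Gamma)$ is an ideal of $\Lie\mb G'$, and
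\[0\ne\mf s(\Gamma_x)\subseteq\mf a\cap\Lie\mb G_x.\]

In case (i) of Lemma \ref{groups}, simplicity gives $\mf a=\Lie\mb G$. In case (ii), take $x$ as origin. The nonzero ideal $\Lie\mb G'$ contains $V$. The space $\mf n=\mf a\cap\Lie\mb L$ is a nonzero ideal of an ideal of the reductive algebra $\Lie\mb L$, hence an ideal of $\Lie\mb L$. By irreducibility, $V=[\mf n,V]\subseteq\mf a$. In both cases $\mf a+\Lie\mb G_x=\Lie\mb G$. Therefore
\[\mu(Y)=\dim\mf a-\dim\mf s(\Gamma_x)\ge\dim\mb X,\]
and $Y$ contains every Kolchin generic point of $\mb X$.

\emph{Step 3.} Take four collinear points of $\mb X$ whose cross-ratio $u\in F$ is generic over $K$. Translate them by an element of $\mb G$ which is Kolchin generic over everything so far. Each translate is Kolchin generic in $\mb X$, so it lies in $Y$ and is the image of a realisation of $s$. The cross-ratio is still $u$. So $u$ is definable over $K$ from four realisations of $s$, a contradiction.
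\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Proposition \ref{const}. For (2), take a regular type $r$ nonorthogonal to both $p$ and $q$. If $r$ is locally modular, apply Proposition \ref{lm}. Otherwise Theorem \ref{dich} allows us to take $r=r_F$. If $F=\C$, apply Proposition \ref{const}. If not, Proposition \ref{field} gives $\bar a\models p^4$ and $\bar b\models q^4$, each forking over $k$ with a generic element of $F$. After applying an automorphism, it is the same element for both. By weight one, $\bar a\nind_k\bar b$. Optimality is shown below.
\end{proof}

\section{On the optimality of the bounds}\label{optimal}

Let $k$ be the algebraic closure of a nonconstant ordinary differential field which is differentially finitely generated over algebraically closed constants. By \cite[Section 4]{FLLN}, some Riccati equation over $k$ has binding group $PGL_2(\C)$. Let $p$ be its generic type, and $q$ the generic type of $\C$. Then $p\not\perp q$. The group is $3$-transitive on the solutions, so no three of them generate a new constant. Thus $p^3\perp^wq^N$ for every $N$. By symmetry, no four in Theorem \ref{main} or Theorem \ref{hered} can be lowered.

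The equations of \cite[Section 6]{FLLN} with $|\mf S_{k,f,y}|=n+2$ are $\C$-internal. By Fact \ref{binding} they have $\kappa=n+2$, so the bound in Theorem \ref{closure} is sharp. The first alternative of that theorem is also needed. The equation of the $j$-function has $\mf S_{k,f,y}$ infinite but $\kappa=1$, because the modular polynomials prevent $p^{(2)}$ from being isolated; see \cite{FS}.

Finally, we show that for partial equations one has to allow dependent solutions in order to get a bound in Theorem \ref{main}(2), even one depending on the Kolchin polynomials.

\begin{prop}
Let $m=2$ and $N\ge1$. There are $k$ and types $p,q\in S(k)$, with Kolchin polynomials $\nu+2$ and $\nu+1$, such that:
\begin{enumerate}
\item $p\not\perp q$, but $p^{(N)}\perp^wq^{(N')}$ for every $N'$;
\item $k^{\diff}$ contains $N$ independent realisations of $p$, but not $N+1$.
\end{enumerate}
\end{prop}

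\begin{proof}
Let $f_0,\dots,f_{N-1}$ be differential indeterminates, and put $k=\mathbb Q\gen{\bar f}^{alg}$. Let $q$ be the generic type of $\ker\delta_1$, and consider the system
\[\delta_1c=0,\qquad\delta_2c=c^3-c^2\ne0,\qquad\delta_1y=\sum_{i<N}f_ic^i.\]
Take $N$ solutions $(c_j,y_j)$ with the $c_j$ distinct. By Rosenlicht's theorem \cite{Ros}, the $c_j$ are algebraically independent over $\mathbb Q$. Solve the Vandermonde system $y_j=\sum_iw_ic_j^i$. Then $\delta_1w_i=f_i$. So the $w_i$ are differentially independent over $\mathbb Q$, and over every differentially algebraic extension of $\mathbb Q$. It follows that the $c_j$ and the $\delta_2^ly_j$ are algebraically independent over $k$. Hence the system isolates a type $p$ with Kolchin polynomial $\nu+2$, and distinctness of the $c_j$ isolates $p^{(N)}$.

Let $\bar u\models q^{(N')}$. It is $\delta_2$-independent over $\mathbb Q(\bar c)$, and $\bar w$ is differentially independent over $\mathbb Q(\bar c)\gen{\bar u}$. So $\bar u$ is $\delta_2$-independent over $k\gen{\bar c,\bar w}$, and $p^{(N)}\perp^wq^{(N')}$.

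If $(c,y)$ is one more independent realisation of $p$, then $y-\sum_iw_ic^i$ realises $q$. So $p\not\perp q$. The type $q$ is not isolated, since each of its formulas has a solution with $\delta_2^lu=0$ for some $l$. Hence $p^{(N+1)}$ is not realised in $k^{\diff}$.
\end{proof}

\end{document}
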